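\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,enumitem,tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newlist{thenum}{enumerate}{1}
\setlist[thenum,1]{label=(\alph*)}

\let\P\relax
\DeclareMathOperator{\P}{\mathbb{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\TV}{TV}
\newcommand*{\kl}[2]{\operatorname{KL}(#1\parallel#2)}
\newcommand*{\inner}[2]{\langle #1,#2\rangle}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\one}{\mathbf{1}}
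\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\x}{\bm{x}}
\newcommand*{\y}{\bm{y}}
\newcommand*{\z}{\bm{z}}
\newcommand*{\w}{\bm{w}}
\newcommand*{\bu}{\bm{u}}
\newcommand*{\bxi}{\bm{\xi}}
\newcommand*{\A}{\bm{A}}
\newcommand*{\G}{\bm{G}}
\newcommand*{\bH}{\bm{H}}
\newcommand*{\I}{\bm{I}}
\newcommand*{\X}{\bm{X}}
\newcommand*{\lo}{\mathrm{lo}}
\newcommand*{\hi}{\mathrm{hi}}
\newcommand*{\ER}{Erd\H{o}s--R\'enyi}

\begin{document}
\title{The detection threshold in noisy and in sparse\\
high-dimensional random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the noisy spherical random geometric graph $\cG(n,p,d,q)$
can be told apart from the \ER{} graph $\cG(n,p)$.
Here $n$ is the number of vertices, $p$ the edge density, $d$ the dimension,
and each pair of vertices follows the geometry with probability $q$.
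For fixed $p$, Liu and R\'acz proved that detection is possible if
$d\ll n^3q^6$ and impossible if $d\gg n^3q^2$ or $nq\to0$.
We close this gap: detection is impossible whenever $d\gg n^3q^6$,
with no further condition on $d$ or $q$.

The method also applies to sparse graphs.
Without noise, we show that detection is impossible if
$d\gg(np\log(1/p))^3$, for all $c/n\le p\le1/2$.
This was known for $p\ge n^{-1+\delta}$.
At constant average degree it lowers the known bound from $\log^{36}n$ to
$\log^3n$ and proves a conjecture of Bubeck, Ding, Eldan, and R\'acz.
Both results follow from nonasymptotic bounds on the Kullback--Leibler
divergence that hold for every connection function.
\end{abstract}

\section{Introduction}\label{se:intro}

A random geometric graph attaches a hidden point to each vertex and favors
edges between nearby points.
An observer who sees only the edges may ask whether the points have left any
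trace, that is, whether the graph differs detectably from one with independent
edges.
The trace fades as the dimension of the hidden space grows.
For dense graphs on the sphere, Bubeck, Ding, Eldan, and
R\'acz~\cite{BDER} located the transition at $d\asymp n^3$
and showed that it is attained by counting signed triangles.

Noise and sparsity both move the transition to lower dimensions.
Liu and R\'acz~\cite{LR} quantified the effect of noise, but their upper and
lower bounds differ by a polynomial factor.
The effect of sparsity was recently determined for polynomially growing
degrees~\cite{DMSWX2}, while smaller degrees remained open.
In both problems the missing step is to show that no test improves on signed
triangles.
This paper supplies that step.

\subsection{Random geometric graphs}
Let $d\ge2$, and let $\x_1,\dots,\x_n$ be independent uniform points of
$\mathbb{S}^{d-1}$.
Let $K\colon[-1,1]\to[0,1]$ be measurable, and put
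$p\coloneqq\E K(\inner{\x_1}{\x_2})$.
For $q\in[0,1]$, the graph $\cG_K(n,p,d,q)$ on $[n]$ joins each pair
$\{i,j\}$, independently given the points, with probability
\[
(1-q)p+qK(\inner{\x_i}{\x_j}).
\]
The function $K$ may depend on all the other parameters.
The main example is the step function $K(t)=\one\{t\ge t_{p,d}\}$,
where $t_{p,d}$ is the threshold that gives density $p$.
In this case we drop the subscript and write $\cG(n,p,d,q)$;
this is the model of~\cite{LR}.
Setting $q=1$ gives the hard random geometric graph $\cG(n,p,d)$,
and setting $q=0$ gives $\cG(n,p)$.

\subsection{Main results}
We test $\cG(n,p)$ against the geometric model.
Limits are taken as $n\to\infty$, and parameters not declared fixed may depend
on $n$.

\begin{theorem}[Detecting geometry under noise]\label{th:noisy}
Fix $p\in(0,1)$.
\begin{thenum}
\item (Impossibility) If $n^3q^6/d\to0$, then
$\TV(\cG(n,p),\cG(n,p,d,q))\to0$.
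\item (Possibility, \cite[Theorem~1.1(b)]{LR}) If $n^3q^6/d\to\infty$, then
$\TV(\cG(n,p),\cG(n,p,d,q))\to1$.
\end{thenum}
\end{theorem}

Part (a) is the new statement.
In~\cite{LR} the same conclusion requires $nq\to0$ or $n^3q^2/d\to0$,
and finding the true boundary is the first open problem posed there.
Part (a) also covers bounded $d$, where the condition becomes $nq^2\to0$.
Since the test in part (b) counts signed triangles, there is no intermediate
phase in which detection is possible but computationally hard.

\begin{corollary}[Phase diagram]
Fix $p\in(0,1)$ and $\alpha,\beta>0$, and let $d=\lceil n^\alpha\rceil$ and
$q=n^{-\beta}$.
Then $\TV(\cG(n,p),\cG(n,p,d,q))$ tends to $0$ if $\alpha+6\beta>3$ and to $1$
if $\alpha+6\beta<3$.
\end{corollary}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=2.4]
\fill[green!35] (0,0)--(0,0.5)--(3,0)--cycle;
\fill[red!40] (0,0.5)--(0,1)--(1,1)--(3,0)--cycle;
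\fill[red!15] (0,1)--(0,1.3)--(3.4,1.3)--(3.4,0)--(3,0)--(1,1)--cycle;
\draw[->] (0,0)--(3.55,0) node[right]{$\alpha$};
\draw[->] (0,0)--(0,1.42) node[left]{$\beta$};
\draw[thick] (0,0.5) node[left]{$\frac12$}--(3,0) node[below]{$3$};
\draw[dashed] (0,1) node[left]{$1$}--(1,1)--(3,0);
\node at (0.6,0.17){\small possible};
\node at (0.8,0.68){\small impossible (new)};
\node at (2.5,0.95){\small impossible \cite{LR}};
\end{tikzpicture}
\caption{Detection in $\cG(n,p,d,q)$ for $d=n^\alpha$ and $q=n^{-\beta}$.}
\end{figure}

Our second result concerns the hard model at every density down to constant
average degree.

\begin{theorem}[Detecting geometry in sparse graphs]\label{th:sparse}
Fix $c_0>0$ and let $c_0/n\le p\le1/2$.
If $(np\log(1/p))^3/d\to0$, then $\TV(\cG(n,p),\cG(n,p,d))\to0$.
\end{theorem}

Signed triangles detect the geometry when
$d\ll(np\log(1/p))^3$~\cite{BDER,LMSY}, so this condition is sharp.
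The case $p=c_0/n$, where it reads $d\gg\log^3n$, was conjectured
in~\cite{BDER}, and the general case in~\cite{LMSY}.

Both theorems are consequences of the following bounds, which use no property
of $K$ other than its mean.

\begin{theorem}\label{th:kl_dense}
For each $p\in(0,1)$ there is a constant $C_p$, depending only on $p$,
such that if $d\ge C_pn^3q^6$, then
\[
\kl{\cG_K(n,p,d,q)}{\cG(n,p)}\le C_p\frac{n^3q^6}{d}.
\]
\end{theorem}

\begin{theorem}\label{th:kl_sparse}
There is an absolute constant $C$ with the following property.
Let $p\in(0,1/2]$ and $q\in(0,1]$, and put $L\coloneqq\log(1/p)$ and
$\Lambda\coloneqq\log(1/(pq^2))$.
If
\begin{equation}\label{eq:hyp}
d\ge CL^2\bigl(\Lambda+npq+(npq^2)^2\Lambda\bigr),
\end{equation}
then
\[
\kl{\cG_K(n,p,d,q)}{\cG(n,p)}\le C\frac{(npq^2)^3L^2\Lambda}{d}.
\]
\end{theorem}

Neither bound contains the other.
For fixed $p$, the second loses a factor of $\log(1/q)$ and needs
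$d\gtrsim nq$.

\subsection{Related work}
The loss of geometry in high dimensions was first proved by Devroye,
Gy\"orgy, Lugosi, and Udina~\cite{DGLU}.
For sparse hard graphs, Brennan, Bresler, and Nagaraj~\cite{BBN} went below
$n^3$.
Liu, Mohanty, Schramm, and Yang~\cite{LMSY} proved indistinguishability for
$d\gg\log^{36}n$ at constant average degree.
In 2026 the conjectured threshold was obtained for
$p\ge n^{-1/5}\operatorname{polylog}n$ by Hunter, Milojevi\'c, and
Sudakov~\cite{HMS}, and by Du, Mao, Sun, Wu, and Xu, first for
$p\gtrsim n^{-2/3}/\log n$~\cite{DMSWX1} and then for $p\ge n^{-1+\delta}$
with $\delta>0$ fixed~\cite{DMSWX2}.
Theorem~\ref{th:sparse} is therefore new when $np=n^{o(1)}$.

For soft graphs, sharp thresholds are known for smooth connection functions
(Mao, Wu, and Xu~\cite{MWX}), for further classes of fixed functions (Huang and
Li~\cite{HL}), and for polynomials of bounded degree (Luo~\cite{Luo}).
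These classes do not include a step whose height $q$ tends to zero.
The threshold $n^3q^6$ is the one predicted by the spectral conjecture
of~\cite{MWX}, although that conjecture fails in general~\cite{Luo}.
G\"obel, Pappik, and Schiller~\cite{GPS} found essentially tight thresholds for
a bipartite Gaussian version of the noisy model.
Bangachev and Bresler~\cite{BB} studied low-degree tests through bounds on
signed subgraph counts.

Our proof follows a known scheme.
One exposes the vertices one at a time~\cite{BBN,LMSY} and expands each
increment of the divergence in posterior means of functions of the latent
points~\cite{MWX}.
The closest work is~\cite{DMSWX2}.
It bounds these means by a cavity recurrence, discards high Fourier levels by
truncation, and controls small denominators by the divergence increment itself.
We use all three of these ideas.
The recurrence of~\cite{DMSWX2} involves spherical harmonics of bounded
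degree, with cutoffs that depend on $\delta$.

There are three new ingredients.
First, our induction runs over all functions, of any number of points, that
have mean zero in one argument.
This class is closed under the recurrence, so no harmonic expansion is needed.
Second, we prove a moment bound for signed stars that is uniform in their size
(Lemma~\ref{le:star}).
It rests on the cancellation of low-order Taylor terms, a mechanism also used
in~\cite{GPS}.
Third, in the dense case we control denominators by negative moments
(Lemma~\ref{le:neg}), which avoids any logarithmic loss, even for bounded $d$.

\subsection{Open problems}
We do not treat the critical window $d\asymp n^3q^6$.
For $q=1$, the limiting log-likelihood ratio was found by Mao and
Wee~\cite{MW}.
When $p$ and $q$ both vanish, we do not know the threshold in the range
excluded by~\eqref{eq:hyp}.
Our argument also uses that every point has the same expected degree,
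so it does not cover the Gaussian dot product model of~\cite[Section~5]{LR}.

\subsection{Outline of the paper}
Section~\ref{se:pre} describes the effect of adding one vertex.
Section~\ref{se:star} contains the only geometric input, the bound on signed
stars.
Theorems~\ref{th:kl_dense} and~\ref{th:noisy}(a) are proved in
Section~\ref{se:dense}, and Theorems~\ref{th:kl_sparse} and~\ref{th:sparse} in
Section~\ref{se:sparse}.

\section{Notations and preliminaries}\label{se:pre}
Integrals over the sphere use the uniform probability measure, and
$\norm{\cdot}_r$ is the $L^r$ norm for products of this measure.
Without a subscript, $\norm{\cdot}$ is the Euclidean or operator norm.
The positive constants $C$ and $c$ may change from line to line.
They are absolute, except in Section~\ref{se:dense}, where they may depend on
$p$.
We use Pinsker's inequality $\TV^2\le\operatorname{KL}/2$ and the bound
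\begin{equation}\label{eq:binom}
\binom nm m^{m/2}\le(en)^m.
\end{equation}

Taking the complement of the graph replaces $(K,p)$ by $(1-K,1-p)$.
We may therefore assume throughout that $p\le1/2$, and also that $q>0$.
Put
\[
L\coloneqq\log\frac1p\ge\log2,\qquad
\rho\coloneqq\frac{q^2p}{1-p}\le1,\qquad
s(\x,\y)\coloneqq\frac{K(\inner{\x}{\y})}{p}-1.
\]
For every $\x$,
\begin{equation}\label{eq:s}
\int s(\x,\y)\,d\y=0,\qquad \int\abs{s(\x,\y)}\,d\y\le2,\qquad
s\ge-1,\qquad \abs{s}\le e^L.
\end{equation}
Standardize an edge indicator $a$ as $\xi=(a-p)/\sqrt{p(1-p)}$.
Given the endpoints $\x$ and $\y$, the law of the edge has density
\begin{equation}\label{eq:edge}
1+\sqrt\rho\,\xi\,s(\x,\y)\in[1-q,\,1/p]
\end{equation}
with respect to the Bernoulli$(p)$ law.

\begin{definition}[Signed stars]
For $m\ge0$ and a function $g$ on the sphere, let
\[
(R_mg)(\w_1,\dots,\w_m)\coloneqq\int g(\y)\prod_{j=1}^ms(\y,\w_j)\,d\y,
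\qquad \phi_m\coloneqq R_m1.
\]
\end{definition}

\begin{definition}[Centered functions]
A function $\psi$ of $k\ge1$ points is \emph{centered} if it has an argument
over which its integral vanishes, whatever the other arguments are.
If $\A$ is the geometric graph on $N\ge k$ vertices, let
\[
\cM_N(\psi)\coloneqq\E\bigl[\E[\psi(\x_1,\dots,\x_k)\mid\A]^2\bigr].
\]
\end{definition}

By exchangeability, the choice of the $k$ vertices does not matter.
The map $\psi\mapsto\cM_N(\psi)^{1/2}$ is a seminorm, and
$\cM_N(\psi)\le\norm{\psi}_2^2$.
By~\eqref{eq:s}, $R_mg$ is centered for $m\ge1$, and $\phi_1=0$.
Our aim is to gain a factor of order $\rho$ in the bound on $\cM_N(\psi)$ when
$\psi$ is centered.

Let $0\le N<n$, and let $\A$ be the geometric graph on $[N]$, with points
$\X=(\x_1,\dots,\x_N)$.
Add a vertex $0$ with point $\x_0$, and let $\bxi=(\xi_1,\dots,\xi_N)$ be its
standardized edges.
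We write $\E_{\bxi}$ for the average over independent standardized
Bernoulli$(p)$ variables $\xi_i$.
We write $\E_0$ and $\P_0$ for the law under which $\bxi$ has this
distribution and is independent of $(\X,\A)$.
The products $\xi_S\coloneqq\prod_{i\in S}\xi_i$ are orthonormal under
$\E_{\bxi}$.
For each fixed value of $\bxi$, define
\[
F(\y)\coloneqq\prod_{i=1}^N\bigl(1+\sqrt\rho\,\xi_is(\y,\x_i)\bigr),\qquad
D\coloneqq\E\Bigl[\int F(\y)\,d\y\Bigm|\A\Bigr].
\]
For $U\subseteq[N]$ and a function $\psi=\psi(\x_0,\x_U)$, define
\begin{equation}\label{eq:T}
T_\psi\coloneqq\E\Bigl[\int\psi(\y,\x_U)F(\y)\,d\y\Bigm|\A\Bigr]
=\sum_{S\subseteq[N]}\rho^{\abs S/2}\xi_S\E[\psi_S\mid\A],
\end{equation}
where $\psi_S\coloneqq\int\psi(\y,\x_U)\prod_{i\in S}s(\y,\x_i)\,d\y$.
Taking $\psi=1$ gives
\begin{equation}\label{eq:D}
D=1+\sum_{\abs S\ge2}\rho^{\abs S/2}\xi_S\E[\phi_{\abs S}(\x_S)\mid\A].
\end{equation}

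\begin{proposition}[Adding a vertex]\label{pr:add}
Let $\ell(u)\coloneqq u\log u-u+1$ and $\delta_N\coloneqq\E_0\ell(D)$.
Then
\[
\kl{\cG_K(n,p,d,q)}{\cG(n,p)}=\sum_{N=0}^{n-1}\delta_N.
\]
Moreover, for every event $\cE$ determined by $\A$, with the convention
$0/0=0$,
\begin{equation}\label{eq:bayes}
\E\bigl[\one_\cE\E[\psi\mid\A,\bxi]^2\bigr]=\E_0[\one_\cE T_\psi^2/D].
\end{equation}
In particular, $\cM_{N+1}(\psi)=\E_0[T_\psi^2/D]$.
\end{proposition}
\begin{proof}
The point $\x_0$ is independent of $(\X,\A)$.
By~\eqref{eq:edge}, the law of $\bxi$ given $(\x_0,\X,\A)$ has density
$F(\x_0)$ with respect to the product law.
Its law given $\A$ therefore has density $D$.
The first claim is now the chain rule for the divergence.
Bayes' rule gives $\E[\psi\mid\A,\bxi]=T_\psi/D$, which
proves~\eqref{eq:bayes}.
\end{proof}

Suppose that $\psi$ has $k=\abs U+1$ arguments and is centered in $\x_0$.
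Then $\psi_\emptyset=0$, and the other sets in~\eqref{eq:T} are of two kinds.
\begin{itemize}
\item An \emph{outer} set $S$ is disjoint from $U$. If $\abs S=m\ge1$, then
$\psi_S=R_m[\psi(\cdot,\x_U)](\x_S)$ is a centered function of $k-1+m$ points.
We bound these terms by induction on $N$.
\item An \emph{inner} set has the form $S=J\cup S'$, where
$\emptyset\ne J\subseteq U$ and $S'\cap U=\emptyset$.
These terms already carry a factor $\rho^{\abs J}$, and the bound
$\cM_N(\psi_S)\le\norm{\psi_S}_2^2$ suffices for them.
\end{itemize}

\section{Moments of signed stars}\label{se:star}
This section proves the following estimate.

\begin{lemma}\label{le:star}
There are absolute constants $c_*$ and $C$ such that, for every integer
$a\ge2$ and every $b\ge1$ with $abL^2\le c_*d$,
\[
\norm{\phi_a}_b\le\bigl(CL\sqrt{ab/d}\bigr)^{a/2}.
\]
\end{lemma}

\begin{corollary}\label{co:smooth}
If $m\ge1$, $r\ge2$ is an even integer, and $2mrL^2\le c_*d$, then
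\[
\norm{R_mg}_r^2\le\bigl(CL\sqrt{mr/d}\bigr)^m\norm{g}_2^2.
\]
If $C$ may depend on $p$, then this bound and Lemma~\ref{le:star} hold without
the conditions on $d$.
\end{corollary}
\begin{proof}
Expand the $r$th power and integrate over $\w_1,\dots,\w_m$ first.
By Cauchy--Schwarz,
\[
\norm{R_mg}_r^r
=\E\Bigl[\prod_{i=1}^rg(\y_i)\cdot\phi_r(\y_1,\dots,\y_r)^m\Bigr]
\le\norm{g}_2^r\norm{\phi_r}_{2m}^m.
\]
Now apply Lemma~\ref{le:star} with $a=r$ and $b=2m$.
For the last claim, if $abL^2>c_*d$, then
$\abs{\phi_a}\le p^{-a}\le(C_p\sqrt{ab/d})^{a/2}$.
\end{proof}

For the rest of the section assume that $aL^2\le c_*d$.
By taking $c_*$ small, we may assume that $d$ is large, that $a\le d/20$, and
that $L/\sqrt d$ is small.

\subsection{Comparison with a Gaussian in one coordinate}
Let $h(u)\coloneqq K(u/\sqrt d)/p-1$ for $\abs u\le\sqrt d$, and $h(u)\coloneqq0$
otherwise.
Let $z$ be standard normal, and put $\mu\coloneqq\E h(z)$ and
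$h_0\coloneqq h-\mu$.

\begin{lemma}\label{le:one}
We have $\abs\mu\le CL/\sqrt d$.
Moreover, $\E[(1+\abs{h_0(z)})e^{\lambda z^2}]\le Ce^{4\lambda L}$ for
$0\le\lambda\le1/4$.
\end{lemma}
\begin{proof}
Let $\eta=L/\sqrt d$ and $u_0^2=10L/\sqrt\eta$, so that $u_0^4/d=100\eta$.
The density of $\sqrt d\inner{\x_1}{\x_2}$ is
$f_1(u)=c_d(1-u^2/d)_+^{(d-3)/2}$, where $c_d=(2\pi)^{-1/2}(1+O(1/d))$.
On $[-u_0,u_0]$, the ratio of the standard normal density to $f_1$ is
$\exp(O((1+u^4)/d))=1+O(\eta)$.
Outside this interval both laws have mass at most $2e^{-u_0^2/2}$.
The contribution of the tails to the integral of $\abs h$ is thus at most
$2e^{L-5L/\sqrt\eta}\le C\eta$.
Since $\int hf_1=0$ and $\int\abs hf_1\le2$, we get $\abs\mu\le C\eta$ and
$\E\abs{h(z)}\le C$.

For the second claim, the region $z^2\le4L$ contributes at most
$Ce^{4\lambda L}$.
The rest contributes at most $Ce^L\E[e^{z^2/4};z^2>4L]\le C$.
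\end{proof}

\subsection{A bound for fixed leaves}
Let $\G$ be the Gram matrix of unit vectors $\y_1,\dots,\y_a$, and put
\[
\Delta\coloneqq\min\{\norm{\G-\I},1\},\qquad Z\coloneqq\Delta+\sqrt{a/d}.
\]

\begin{lemma}\label{le:point}
We have $\abs{\phi_a(\y_1,\dots,\y_a)}\le(CLZ)^{a/2}e^{10aLZ}$.
\end{lemma}
\begin{proof}
If $\Delta\ge1/10$, this follows from $\abs{\phi_a}\le e^{aL}$.
Assume that $\Delta<1/10$.

\emph{Step 1: a Gaussian representation.}
Let $\nu=(d-a-2)/2$, so that $\nu\ge\max\{4,2a\}$.
For uniform $\w$, the vector $\bu=(\sqrt d\inner{\y_i}{\w})_{i\le a}$ has
density
\[
\frac{\Gamma(d/2)}{(\pi d)^{a/2}\,\Gamma((d-a)/2)\sqrt{\det\G}}
\Bigl(1-\frac{\bu^\top\G^{-1}\bu}{d}\Bigr)_+^\nu .
\]
Because $\Gamma(d/2)/\Gamma((d-a)/2)\le(d/2)^{a/2}$, the prefactor is at most
$2^a(2\pi)^{-a/2}$.
Fourier inversion for the function $v_+^\nu e^{-\nu v}$ gives, for real $x$,
\[
(1-x)_+^\nu=\int_{\mathbb R}\omega(t)e^{-(\nu+\mathrm it)x}\,dt,\qquad
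\omega(t)\coloneqq\frac{\Gamma(\nu+1)\,e^{\nu+\mathrm it}}
{2\pi(\nu+\mathrm it)^{\nu+1}}.
\]
By Stirling's formula,
$\abs{\omega(t)}\le C\nu^{-1/2}(1+t^2/\nu^2)^{-\nu/2}$.
For $1\le j\le\nu/2$, Bernoulli's inequality gives
\[
(1+t^2/\nu^2)^{\nu/4}\ge\bigl(1+t^2/(2j\nu)\bigr)^{j/2}
\ge\abs t^j(2j\nu)^{-j/2}.
\]
It also gives $(1+t^2/\nu^2)^{\nu/4}\ge1+t^2/(4\nu)$.
Hence
\begin{equation}\label{eq:omega}
\int\abs{\omega(t)}\,\abs t^j\,dt\le C(jd)^{j/2},\qquad 0\le j\le a,
\end{equation}
with $0^0=1$.
Let $\z$ be standard normal in $\mathbb R^a$, and let
$\bH_t=\frac{\nu+\mathrm it}{d}\G^{-1}-\frac12\I$.
We obtain
\begin{equation}\label{eq:rep}
\abs{\phi_a}\le2^a\int\abs{\omega(t)}\,
\Bigl\lvert\E\Bigl[\prod_{i=1}^ah(z_i)\,e^{-\z^\top\bH_t\z}\Bigr]\Bigr\rvert\,dt.
\end{equation}
Since $\norm{\G^{-1}-\I}\le2\Delta$, we have
$\norm{\operatorname{Re}\bH_t}\le\Delta+a/d$ and
\[
\norm{\bH_t}\le\beta_t\coloneqq\Delta+a/d+2\abs t/d.
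\]

\emph{Step 2: cancellation.}
Write $\prod_ih(z_i)=\sum_{I\subseteq[a]}\mu^{a-\abs I}\prod_{i\in I}h_0(z_i)$.
Fix $I$ and let $j=\lceil\abs I/2\rceil$.
In the Taylor series of $e^{-\z^\top\bH_t\z}$, the terms of order less than
$j$ are polynomials in $\z$ of degree less than $\abs I$.
Each of their monomials omits a variable $z_i$ with $i\in I$.
Since $\E h_0(z_i)=0$, these terms are orthogonal to $\prod_{i\in I}h_0(z_i)$.
The remainder has modulus at most
\[
\frac{(\beta_t\norm{\z}^2)^j}{j!}\,e^{(\Delta+a/d)\norm{\z}^2}
\le(16L\beta_t)^je^{\lambda\norm{\z}^2},\qquad
\lambda\coloneqq\frac1{16L}+\Delta+\frac ad\le\frac14.
\]
Apply Lemma~\ref{le:one} in each coordinate and use $aL/d\le C$.
This gives
\[
\Bigl\lvert\E\Bigl[\prod_{i\in I}h_0(z_i)\,e^{-\z^\top\bH_t\z}\Bigr]\Bigr\rvert
\le C^a(L\beta_t)^je^{4aL\Delta}.
\]
By~\eqref{eq:omega}, $\int\abs{\omega(t)}\beta_t^j\,dt\le C^aZ^j$.
Also $\abs\mu\le C(L/\sqrt d)^{1/2}\le C(LZ)^{1/2}$.
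The set $I$ therefore contributes at most
$C^a(LZ)^{(a-\abs I)/2+j}e^{4aLZ}$ to~\eqref{eq:rep}.
The exponent of $LZ$ is $a/2$ or $(a+1)/2$, and $(LZ)^{1/2}\le e^{LZ}$.
Summing over the $2^a$ sets $I$ proves the lemma.
\end{proof}

\subsection{Averaging over the leaves}
We use the following special case of~\cite[Theorem~5.58]{Ver}.

\begin{proposition}\label{pr:gram}
Let the columns of a $d\times a$ matrix, $a\le d$, be independent and uniform
on $\mathbb S^{d-1}$.
For every $t\ge0$, with probability at least $1-2e^{-cdt^2}$, all its singular
values are within $C\sqrt{a/d}+t$ of $1$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{le:star}]
Since $\Delta\le1$, Proposition~\ref{pr:gram} gives
$\P(Z>C\sqrt{a/d}+t)\le2e^{-cdt^2}$ for all $t\ge0$.
Hence $\E e^{c_1dZ^2}\le C^a$ for an absolute constant $c_1>0$.
We also have
\[
Z^{ab/2}\le(Cab/d)^{ab/4}e^{c_1dZ^2/2},\qquad
10abLZ\le\frac{c_1dZ^2}{2}+\frac{C(abL)^2}{d}\le\frac{c_1dZ^2}{2}+Cab.
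\]
The last inequality uses $abL^2\le c_*d$.
Lemma~\ref{le:point} now gives
$\E\abs{\phi_a}^b\le C^{ab}(L^2ab/d)^{ab/4}$.
\end{proof}

\section{Impossibility of detecting geometry in dense graphs}\label{se:dense}
In this section $p$ is fixed and constants may depend on it.
Put $\theta\coloneqq n\rho$ and $\epsilon\coloneqq\theta/\sqrt d$.
By Lemma~\ref{le:star} and Corollary~\ref{co:smooth}, for all $b\ge1$ and
$m\ge0$,
\begin{equation}\label{eq:dense_star}
\norm{\phi_2}_b\le C\sqrt{b/d},\qquad
\norm{R_mg}_4^2\le\bigl(C\sqrt{m/d}\bigr)^m\norm g_2^2.
\end{equation}
For $m=0$, the power in the second bound is read as $1$.

\subsection{Controlling the denominator}
Let $W\coloneqq\E_{\bxi}[(\int F)^{-2}]$, which is a function of $\X$.

\begin{lemma}\label{le:neg}
If $q\le1/2$ and $\theta^3\le d$, then $\norm W_{1/\rho}\le C$ for all $N<n$.
\end{lemma}
\begin{proof}
Let $F_k$ be the product of the first $k$ factors of $F$, and let
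$D_k=\int F_k$ and $W_k=\E_{\bxi}D_k^{-2}$.
Each variable $\sqrt\rho\,\xi_is(\y,\x_i)$ has mean zero under $\E_{\bxi}$.
It is at least $-1/2$, and at most $C\sqrt\rho$ in absolute value.
Taylor's theorem, applied to each factor, gives
\begin{equation}\label{eq:crude}
\E_{\bxi}[F_k(\y)^{-4}F_k(\y')^2]\le(1+C\rho)^k\le e^{C\theta}
\end{equation}
for all $\y$, $\y'$, and $\X$.
Since $\E_{\bxi}D_k=1$, Jensen's inequality gives $W_k\ge1$.

Fix arbitrary points $\x_1,\dots,\x_k$.
Let $f=F_k/D_k$, a probability density on the sphere, and let
$v(\x)=\int s(\y,\x)f(\y)\,d\y$.
Then $D_{k+1}=D_k(1+\sqrt\rho\,\xi_{k+1}v(\x_{k+1}))$.
Let $\widetilde\E$ be the average over $\xi_1,\dots,\xi_k$ with weight
$D_k^{-2}/W_k$.
The inequality $(1+u)^{-2}\le1-2u+Cu^2$, valid for $u\ge-1/2$, gives
\begin{equation}\label{eq:W_step}
W_{k+1}\le W_k\bigl(1+C\rho Y(\x_{k+1})\bigr),\qquad
Y(\x)\coloneqq\widetilde\E[v(\x)^2]\in[0,p^{-2}].
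\end{equation}

We now bound $\int Y$.
Observe that $\int v^2=\iint\phi_2(\y,\y')f(\y)f(\y')\,d\y\,d\y'$.
By~\eqref{eq:dense_star}, $\iint e^{cd\phi_2^2}\le2$.
Jensen's inequality therefore gives
\[
cd\Bigl(\int v^2\Bigr)^2
\le cd\iint\phi_2(\y,\y')^2f(\y)f(\y')\,d\y\,d\y'
\le\log2+2\int f\log f\le\log2+2\log\int f^2.
\]
Using $W_k\ge1$, then $D_k^{-4}\le\int F_k^{-4}$, and then~\eqref{eq:crude},
we get
\[
\widetilde\E\int f^2=W_k^{-1}\E_{\bxi}\Bigl[D_k^{-4}\int F_k^2\Bigr]
\le e^{C\theta}.
\]
By concavity of the square root and the logarithm,
$\int Y\le C\sqrt{(1+\theta)/d}$.
This holds for every choice of $\x_1,\dots,\x_k$.

Since $Y$ is bounded, $(1+C\rho Y)^{1/\rho}\le e^{CY}\le1+C'Y$.
Raise~\eqref{eq:W_step} to the power $1/\rho$, integrate over $\x_{k+1}$, and
iterate from $W_0=1$.
This gives
\[
\norm W_{1/\rho}\le\exp\bigl(C\theta\sqrt{(1+\theta)/d}\bigr).
\]
The right side is bounded when $\theta^3\le d$.
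\end{proof}

\subsection{Bounding the posterior means}
We need hypercontractivity for biased bits; see~\cite[Chapter~10]{OD}.

\begin{proposition}\label{pr:hyper}
There is a constant $\kappa$, depending only on $p$, such that for all real
coefficients $c_S$,
\[
\Bigl(\E_{\bxi}\Bigl[\Bigl(\sum_Sc_S\xi_S\Bigr)^4\Bigr]\Bigr)^{1/2}
\le\sum_S\kappa^{\abs S}c_S^2.
\]
\end{proposition}

\begin{proposition}\label{pr:post_dense}
There are constants $B$ and $c_2>0$, depending only on $p$, such that the
following holds if $\theta^3\le c_2d$.
For all $k\le N\le n$ and every centered function $\psi$ of $k$ points,
\[
\cM_N(\psi)\le B^k\rho\norm\psi_4^2.
\]
\end{proposition}
\begin{proof}
If $q>1/2$, then $\rho\ge p/4$, and any $B\ge4/p$ works.
Assume that $q\le1/2$.
Note that $\epsilon\le c_2^{1/3}$, so $\epsilon$ is as small as we wish.

We use induction on $N$; for $N=0$ there is nothing to prove.
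Assume the claim for $N$.
Let $\psi(\x_0,\x_U)$ be centered in $\x_0$, with $\abs U=k-1$ and
$\norm\psi_4=1$.
Let $C_W$ be the constant of Lemma~\ref{le:neg}, and let
$\cE=\{\E[W\mid\A]\le eC_W\}$.
By the inequalities of Markov and Jensen,
$\P(\cE^c)\le e^{-1/\rho}\le\rho^2$.
Hence
\[
\E\bigl[\one_{\cE^c}\E[\psi\mid\A,\bxi]^2\bigr]
\le\norm\psi_4^2\,\P(\cE^c)^{1/2}\le\rho.
\]
On $\cE$, convexity gives $\E_{\bxi}D^{-2}\le\E[W\mid\A]\le C$.
By Cauchy--Schwarz, \eqref{eq:T}, and Proposition~\ref{pr:hyper}, on $\cE$ we
have
\[
\E_{\bxi}[T_\psi^2/D]\le C(\E_{\bxi}T_\psi^4)^{1/2}
\le C\sum_S(\kappa\rho)^{\abs S}\E[\psi_S\mid\A]^2.
\]
Together with~\eqref{eq:bayes}, this gives the recurrence
\begin{equation}\label{eq:rec_dense}
\cM_{N+1}(\psi)\le\rho+C\sum_{S\ne\emptyset}(\kappa\rho)^{\abs S}\cM_N(\psi_S).
\end{equation}

Let $S$ be an outer set of size $m$.
Applying~\eqref{eq:dense_star} for each fixed $\x_U$ gives
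$\norm{\psi_S}_4^2\le(C\sqrt{m/d})^m$.
By the induction hypothesis and~\eqref{eq:binom}, the outer sets contribute to
the sum at most
\[
\sum_{m\ge1}\binom nm(\kappa\rho)^mB^{k-1+m}\rho\bigl(C\sqrt{m/d}\bigr)^m
\le B^{k-1}\rho\sum_{m\ge1}(CB\epsilon)^m.
\]
Let $S=J\cup S'$ be an inner set with $\abs J=j$ and $\abs{S'}=m$.
Then $\psi_S$ is $R_m$ applied to
$\psi(\cdot,\x_U)\prod_{i\in J}s(\cdot,\x_i)$, and so
$\norm{\psi_S}_2^2\le p^{-2j}(C\sqrt{m/d})^m$.
For small $\epsilon$, the inner sets contribute at most
\[
\sum_{j\ge1}\binom{k-1}{j}(C\rho)^j\sum_{m\ge0}(C\epsilon)^m\le C^k\rho.
\]
Thus, for a constant $C_1$ that does not depend on $B$,
\[
\cM_{N+1}(\psi)\le\rho\Bigl(C_1^k+C_1B^{k-1}\sum_{m\ge1}(C_1B\epsilon)^m\Bigr).
\]
Choose $B\ge\max\{2C_1,4/p\}$, and then $c_2$ so small that
$C_1B\epsilon\le1/2$.
Each of the two terms in the parentheses is then at most $B^k/2$.
\end{proof}

\subsection{Concluding the proof}
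Suppose that $\theta^3\le c_2d$, where we decrease $c_2$ if necessary.
We have $\ell(u)\le(u-1)^2$.
By~\eqref{eq:D}, Proposition~\ref{pr:post_dense}, and~\eqref{eq:dense_star}
with $g=1$,
\[
\delta_N\le\E_0(D-1)^2=\sum_{m\ge2}\binom Nm\rho^m\cM_N(\phi_m)
\le\rho\sum_{m\ge2}(CB\epsilon)^m\le\frac{C\rho\theta^2}{d}.
\]
By Proposition~\ref{pr:add}, the divergence is at most $C\theta^3/d$.
Since $\theta\le nq^2$, this proves Theorem~\ref{th:kl_dense}.
Theorem~\ref{th:noisy}(a) follows by Pinsker's inequality.
\qed

\section{Impossibility of detecting geometry in sparse graphs}\label{se:sparse}
Constants are again absolute.
The constant in Proposition~\ref{pr:hyper} grows as $p\to0$, so we argue
differently.
We run the induction over bounded functions and truncate the
expansion~\eqref{eq:T}.
Put
\[
\epsilon\coloneqq n\rho L\sqrt{\Lambda/d},\qquad
M\coloneqq\Bigl\lfloor\frac{c_*d}{10L^2}\Bigr\rfloor.
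\]
Note that $e^{-\Lambda}=pq^2\le\rho\le2pq^2$ and $\Lambda\ge L$.
If the constant in~\eqref{eq:hyp} is large enough, then $\epsilon$ is smaller
than any prescribed absolute constant, and
\begin{equation}\label{eq:M}
M\ge6\Lambda+4e^2npq.
\end{equation}
We assume this from now on.

For $1\le m\le M$, let $r_m$ be the least even integer that is at least
$\Lambda/m$.
Then $r_m\ge2$ and $mr_m\le\Lambda+2m\le\min\{3M,Cm\Lambda\}$.
Corollary~\ref{co:smooth} therefore applies.
With~\eqref{eq:binom}, it gives
\begin{equation}\label{eq:sparse_star}
\binom nm\rho^m\norm{R_mg}_{r_m}^2\le(C\epsilon)^m\norm g_\infty^2,
\qquad 1\le m\le M.
\end{equation}

\subsection{Truncating the expansion}
Write $T_\psi=T_\psi^\lo+T_\psi^\hi$, where $T_\psi^\lo$ collects the terms
of~\eqref{eq:T} with $\abs S\le M$.
Split $D=T_1$ in the same way.

\begin{lemma}\label{le:trunc}
If $\abs\psi\le1$, then $\E_0\abs{T_\psi^\hi}\le e^{-M}$.
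Moreover, $e^{-M}\le\rho$ and $nLe^{-M}\le C\rho\epsilon^2$.
\end{lemma}
\begin{proof}
We have $\sqrt\rho\,\E_{\bxi}\abs{\xi_i}=2pq$.
By~\eqref{eq:s}, $\norm{\psi_S}_1\le2^{\abs S}$ for every $S$.
Hence, by~\eqref{eq:M},
\[
\E_0\abs{T_\psi^\hi}\le\sum_{m>M}\binom nm(4pq)^m
\le\sum_{m>M}\Bigl(\frac{4enpq}{m}\Bigr)^m\le\sum_{m>M}e^{-m}\le e^{-M}.
\]
Also by~\eqref{eq:M}, $e^{-M/2}\le\rho^3$, which gives $e^{-M}\le\rho$.
Finally, $e^{-M/2}\le2/M\le CL^2/d$.
Thus $nLe^{-M}\le Cn\rho^3L^3/d\le C\rho\epsilon^2$.
\end{proof}

\subsection{Bounding the posterior means}
For a constant $B\ge1$, consider the statement
\begin{equation}\label{eq:HN}
\cM_N(\psi)\le B^k\rho\quad
\text{for every centered $\psi$ of $k\le N$ points with $\abs\psi\le1$.}
\tag{$\mathrm H_N$}
\end{equation}
It extends to unbounded functions at a small cost.

\begin{lemma}\label{le:interp}
Assume~\eqref{eq:HN}.
If $\psi$ is a centered function of $k\le N$ points and $1\le m\le M$, then
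\[
\cM_N(\psi)\le9e^{2m}B^k\rho\norm\psi_{r_m}^2.
\]
\end{lemma}
\begin{proof}
Let $r=r_m$ and $\norm\psi_r=1$.
Put $t=\rho^{-1/r}$, so that $t\le e^{\Lambda/r}\le e^m$.
Let $\psi'=\psi\one\{\abs\psi\le t\}$ and $\psi''=\psi-\psi'$.
Then $\norm{\psi''}_2^2\le t^{2-r}=t^2\rho$.
Let $\Pi$ subtract the mean over the argument in which $\psi$ is centered.
Then $\psi=\Pi\psi'+\Pi\psi''$.
The function $\Pi\psi'$ is centered and bounded by $2t$, and $\Pi$ is a
contraction in $L^2$.
Hence $\cM_N(\psi)^{1/2}\le2t\sqrt{B^k\rho}+t\sqrt\rho\le3t\sqrt{B^k\rho}$.
\end{proof}

\begin{lemma}\label{le:incr}
If~\eqref{eq:HN} holds and $B\epsilon$ is below a small absolute constant, then
$\delta_N\le CB^2\rho\epsilon^2$.
\end{lemma}
\begin{proof}
We have $\ell(u)\le(u-1)^2$ and $\ell(u)\le\abs{u-1}\max\{1,\log u\}$.
By~\eqref{eq:edge}, $\log D\le nL$.
Use the first bound when $\abs{D^\hi}\le\abs{D^\lo-1}$ and the second
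otherwise.
This gives
\[
\ell(D)\le4(D^\lo-1)^2+4nL\abs{D^\hi}.
\]
By Lemma~\ref{le:trunc}, the last term has mean at most $C\rho\epsilon^2$.
By~\eqref{eq:D}, Lemma~\ref{le:interp}, and~\eqref{eq:sparse_star},
\[
\E_0(D^\lo-1)^2=\sum_{2\le m\le M}\binom Nm\rho^m\cM_N(\phi_m)
\le\rho\sum_{m\ge2}(CB\epsilon)^m\le CB^2\rho\epsilon^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{pr:post_sparse}
There is an absolute constant $B$ such that, if $\epsilon$ is below a small
absolute constant, then~\eqref{eq:HN} holds for all $N\le n$.
\end{proposition}
\begin{proof}
The case $N=0$ is empty.
Assume~\eqref{eq:HN}, and let $\psi(\x_0,\x_U)$ be centered in $\x_0$, with
$\abs U=k-1$ and $\abs\psi\le1$.
Then $\abs{T_\psi}\le D$, and we claim that
\begin{equation}\label{eq:ratio}
T_\psi^2/D\le8(T_\psi^\lo)^2+2\abs{T_\psi^\hi}+\one\{D<1/2\}.
\end{equation}
If $D<1/2$, the left side is at most $D$.
If $\abs{T_\psi^\hi}>\abs{T_\psi^\lo}$, it is at most
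$\abs{T_\psi}\le2\abs{T_\psi^\hi}$.
In the remaining case it is at most $2T_\psi^2\le8(T_\psi^\lo)^2$.

Since $\ell(u)\ge1/7$ for $u\le1/2$, we have $\P_0(D<1/2)\le7\delta_N$.
Take expectations in~\eqref{eq:ratio}, and use Proposition~\ref{pr:add} and
Lemmas~\ref{le:trunc} and~\ref{le:incr}.
This gives the recurrence
\begin{equation}\label{eq:rec_sparse}
\cM_{N+1}(\psi)\le8\sum_{1\le\abs S\le M}\rho^{\abs S}\cM_N(\psi_S)
+2\rho+CB^2\rho\epsilon^2.
\end{equation}

For an outer set of size $m$, apply Lemma~\ref{le:interp} to $\psi_S$, and
apply~\eqref{eq:sparse_star} for each fixed $\x_U$.
The outer sets contribute to the sum at most
\[
\sum_{m\ge1}9e^{2m}B^{k-1+m}\rho\,(C\epsilon)^m
\le B^{k-1}\rho\sum_{m\ge1}(CB\epsilon)^m.
\]
Now let $S=J\cup S'$ be an inner set with $\abs J=j$, $\abs{S'}=m$, and
$j+m\le M$.
Since $\abs s\le s+2$,
\[
\int\abs{s(\y,\x)s(\y',\x)}\,d\x\le4+\phi_2(\y,\y').
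\]
Write $\psi_S^2$ as a double integral over $\y$ and $\y'$.
Integrate over $\x_{S'}$ first, then use $\abs\psi\le1$, and then integrate
over $\x_J$.
This gives
\[
\norm{\psi_S}_2^2\le\iint\abs{\phi_2}^m(4+\abs{\phi_2})^j
\le\norm{\phi_2}_{2m}^m\bigl(4+\norm{\phi_2}_{2j}\bigr)^j
\le C^j\bigl(CL\sqrt{m/d}\bigr)^m,
\]
where $m$th powers are read as $1$ if $m=0$.
The last step is Lemma~\ref{le:star} with $a=2$, which applies because
$4ML^2\le c_*d$.
By~\eqref{eq:binom}, the inner sets contribute at most
\[
\sum_{j\ge1}\binom{k-1}{j}(C\rho)^j\sum_{m\ge0}(C\epsilon)^m\le C^k\rho.
\]
Inserting both bounds in~\eqref{eq:rec_sparse}, we find an absolute constant
$C_1\ge1$, not depending on $B$, such that
\[
\cM_{N+1}(\psi)\le\rho\Bigl(C_1^k+B^{k-1}\sum_{m\ge1}(C_1B\epsilon)^m
+C_1B^2\epsilon^2\Bigr).
\]
Take $B=3C_1$, and let $\epsilon$ be so small that Lemma~\ref{le:incr} applies
and $C_1B\epsilon\le1/2$.
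Each of the three terms in the parentheses is then at most $B^k/3$, which
proves $(\mathrm H_{N+1})$.
\end{proof}

\subsection{Concluding the proof}
By Proposition~\ref{pr:post_sparse} and Lemma~\ref{le:incr},
$\delta_N\le C\rho\epsilon^2$ for every $N<n$.
Proposition~\ref{pr:add} then gives
\[
\kl{\cG_K(n,p,d,q)}{\cG(n,p)}\le Cn\rho\epsilon^2
=C\frac{(n\rho)^3L^2\Lambda}{d}.
\]
Since $\rho\le2pq^2$, this proves Theorem~\ref{th:kl_sparse}.

For Theorem~\ref{th:sparse}, take $q=1$, so that $\Lambda=L$.
Since $np\ge c_0$ and $L\ge\log2$, the right side of~\eqref{eq:hyp} is at most
$(npL)^3$ times a constant depending on $c_0$.
If $(npL)^3/d\to0$, then~\eqref{eq:hyp} holds for all large $n$, and the
divergence is at most $C(npL)^3/d\to0$.
Pinsker's inequality completes the proof.
\qed

\end{document}
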